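# Nonunique tangent maps of harmonic maps in the lowest dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An energy minimizing map from the 3-ball to a smooth closed 3-manifold can have a continuum of tangent maps at an isolated singularity. With a 4-dimensional target, this happens for an open set of boundary values. If minimality is not required, it happens for a harmonic map from the 4-ball to a 2-sphere with a smooth metric.

---

Let $B^m$ be the unit ball in $\mathbb R^m$ and let $N$ be a closed $C^\infty$ riemannian manifold. A map $f\in W^{1,2}(B^m,N)$ is *energy minimizing* if no map with the same boundary values has smaller energy $E(f)=\int|Df|^2$. As in [W], we call a finite energy map *harmonic* if it is smooth and solves the Euler–Lagrange equations outside a finite set. A *tangent map* to $f$ at $a$ is a weak limit of maps $x\mapsto f(a+r_ix)$ with $r_i\to0$. Schoen and Uhlenbeck [SU1] showed that the singular set of a minimizer has codimension at least three, and that its tangent maps exist and are homogeneous of degree zero.

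Simon [S] proved that the tangent map is unique if $N$ is analytic and some tangent map is smooth away from the origin. Gulliver and White [GW] proved uniqueness for smooth $N$ when $m=3$ and $\dim N=2$. In the other direction, White [W] announced minimizers from $B^4$ to a 5-manifold with a continuum of tangent maps, for an open set of boundary values. He also constructed a harmonic example from $B^3$ to a 4-manifold, and he asked whether uniqueness holds whenever $N$ is a surface. Hirsch [H] has since constructed minimizing examples for the $p$-energy, with $m$ large and $\dim N>m$.

We prove the following.

**Theorem 1.** *There are a $C^\infty$ metric on $N=S^2\times S^1$ and a smooth map $\partial B^3\to N$ that bounds exactly one energy minimizing map. The minimizer is smooth except at $0$, where it has a continuum of tangent maps with distinct images.*

**Theorem 2.** *There are a $C^\infty$ metric on $N=S^2\times T^2$ and a nonempty open set $U$ of smooth maps $\partial B^3\to N$ with the following property. Every energy minimizing map with boundary values in $U$ has exactly one singular point, and has there a continuum of tangent maps with distinct images.*

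**Theorem 3.** *There are a $C^\infty$ metric on $S^2=\mathbb C\cup\{\infty\}$, a number $r_0>0$, and a harmonic map from $B^4\subset\mathbb C^2$ to $S^2$, smooth except at $0$, whose tangent maps at $0$ are exactly*
$$e^x\,\frac{z_1^6-z_2^6}{z_1^6+z_2^6},\qquad x\in\mathbb C,\quad |x|=r_0 .$$

In Theorem 1 the domain dimension is the least in which minimizers have singularities, and by [GW] the target dimension is then the least possible. Theorem 2 lowers both dimensions in White's theorem and keeps the open set. Theorem 3 answers White's question negatively for harmonic maps, in the first dimension not covered by [GW]. We do not claim that its map is minimizing.

The idea of a flat potential with a spiral valley is White's, as is the limiting argument that ends the proof of Theorem 3. Reduction to a function on the space of Jacobi fields goes back to [S] and [AS]. White's targets contain two extra dimensions on which the potential can be written down. In Theorems 1 and 3 there is no room for these, and the main task is to produce the potential from the metric in another way.

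**Proof of Theorems 1 and 2.** Let $\varphi$ and $\lambda$ be longitude and latitude on the unit sphere $S^2$. For $\xi\in\mathbb R^2$, let $C_\xi$ be the great circle $\tan\lambda=\xi_1\cos\varphi+\xi_2\sin\varphi$. We begin with a two-parameter family of minimal spheres in a 3-manifold that are only slightly unstable. (For other families of minimal spheres, and their relation to the Funk transform used below, see [AMN].)

Regard $S^3$ as $\mathbb R\times S^2$ with two poles added, and consider metrics
$$\bar g=e^{-2W(\sigma)}\bigl(b^{-2}d\sigma^2+b^2d\omega^2\bigr),\qquad(\sigma,\omega)\in\mathbb R\times S^2 .$$
Here $W$ is even, $b=b(\sigma,\omega)>0$, and $W'=b=1$ for large $\sigma$. We require $b$ to be invariant under $\sigma\mapsto-\sigma$, under $\omega\mapsto-\omega$, and under $\lambda\mapsto-\lambda$. Then $\bar g$ is euclidean near the poles. A graph $\lambda(\sigma,\varphi)$ has area
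$$\int e^{-2W}\sqrt{\cos^2\lambda+\lambda_\varphi^2+b^4\lambda_\sigma^2\cos^2\lambda}\;d\sigma\,d\varphi. \tag{1}$$
So, whatever $b$ is, the closure $\Sigma_\xi$ of $\mathbb R\times C_\xi$ is a minimal sphere. Its area element is $e^{-2W}d\sigma\,d\ell$, where $d\ell$ is arclength on $C_\xi$. In Fermi coordinates about $\Sigma_0$ we have $\bar g=dy^2+\bar\gamma_y$ with $\bar\gamma_{-y}=\bar\gamma_y$. Put $\gamma=\bar\gamma_0$.

Let $\Gamma\subset O(3)$ be generated by $\operatorname{diag}(1,1,-1)$ and $\operatorname{diag}(-1,-1,1)$. Let these act on $S^3$ by $\sigma\mapsto-\sigma$ and $\omega\mapsto-\omega$, respectively.

**Lemma 1.** *One can choose $b$, $W$, and a $\Gamma$-equivariant conformal identification of $S^2$ with $\Sigma_0$ so that the following hold.*

1. *If $q=\frac12\operatorname{tr}\partial_y^2\bar\gamma_y|_{y=0}$, then the lowest eigenvalue of $-\Delta+q$ exceeds $-\frac14$. (The trace and the Laplacian are those of the round metric.)*
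2. *The equivariant conformal diffeomorphisms $S^2\to\Sigma_\xi$, for small $\xi$, form a manifold $Z$ of harmonic maps of energy $e_0=2\operatorname{area}(\gamma)$. On equivariant variations, the second variation of energy at $z\in Z$ is nonnegative, with kernel $T_zZ$.*

*Proof.* Choose a positive, even, $\pi$-periodic function $p(\varphi)$ of mean $1$ such that
$$\int(\lambda_\varphi^2+\tfrac14p^2\lambda^2)\,d\varphi\ge2\int\lambda^2d\varphi\quad\text{for all }\lambda\in C^\infty(S^1). \tag{2}$$
A rapidly oscillating $p$ whose square has mean greater than $8$ will do. Let $\Phi$ be the inverse of $\varphi\mapsto\int_0^\varphi p$. Write the round metric as $\operatorname{sech}^2\alpha\,(d\alpha^2+d\beta^2)$ and set
$$\varphi=\chi(\alpha)\Phi(\beta)+(1-\chi(\alpha))\beta,$$
where $\chi$ is an even cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

The gradient lines of $\varphi$ solve $d\alpha/d\beta=\varphi_\alpha/\varphi_\beta$. The right side is odd and $\pi$-periodic in $\beta$, so these lines are even about $0$ and $\pi/2$, hence $\pi$-periodic. Label each by its value $\sigma$ at $\beta=0$. Then $(\sigma,\varphi)$ are orthogonal coordinates, and
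$$d\alpha^2+d\beta^2=J\,(b^{-2}d\sigma^2+b^2d\varphi^2)$$
for positive functions $J$ and $b$. For $|\sigma|\ge2$ we have $(\sigma,\varphi)=(\alpha,\beta)$. For $|\sigma|\le1$ we have $\sigma=\alpha$ and $J=b^2=p$. Extend $\log b$ off the equator by multiplying it by an even cutoff in $\lambda$. This defines $b$ and the identification.

The normal displacement corresponding to a small $\lambda$ is $y=e^{-W}b\lambda$. By (1), the second variation of area is
$$\int_{S^2}|\nabla y|^2+qy^2=\int e^{-2W}\bigl(b^4\lambda_\sigma^2+\lambda_\varphi^2-\lambda^2\bigr)\,d\sigma\,d\varphi. \tag{3}$$
Also $\int_{S^2}y^2=\int e^{-2W}Jb^2\operatorname{sech}^2\alpha\;\lambda^2\,d\sigma\,d\varphi$. To prove assertion 1 we may assume that $y$ vanishes near the poles.

Take an odd function $\zeta(\sigma)$ that is positive for $\sigma>0$, equals $1$ for $\sigma\ge3$, and has $\zeta'(0)=0$. Expanding $\int e^{-2W}(b^2\lambda_\sigma-\zeta b^{-2}\lambda)^2\ge0$ gives
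$$\int e^{-2W}b^4\lambda_\sigma^2\ge\int e^{-2W}P\lambda^2,\qquad P=2W'\zeta-\zeta'-\zeta^2b^{-4}.$$
Choose $\eta<1$ so that $|\zeta'|+\zeta^2b^{-4}\le\frac14$ and $\operatorname{sech}^2\sigma\ge\frac34$ for $|\sigma|\le\eta$. Then choose $W'$ nonnegative on $[0,\eta]$, large on $[\eta,3]$, at least $1$ on $[3,4]$, and equal to $1$ afterward. We get $P\ge-\frac14$ everywhere and $P\ge1$ for $|\sigma|\ge\eta$.

Now add $\frac14\int y^2$ to (3), and use (2) where $|\sigma|\le\eta$. The result is at least
$$\tfrac14\int_{|\sigma|\le\eta}e^{-2W}\lambda^2\,d\sigma\,d\varphi+\tfrac14\int_{|\sigma|\ge\eta}y^2\ \ge\ c\int_{S^2}y^2.$$
This proves assertion 1.

Uniformization depends smoothly on the metric, so $Z$ is a manifold. Its fibers over $\xi$ are finite unions of circles. Since $\Sigma_0$ is totally geodesic, the second variation of energy at $\xi=0$ splits into tangential and normal parts. The tangential part is nonnegative and vanishes exactly on conformal fields. The normal part is (3).

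An equivariant normal field vanishes at the poles and has $\lambda(\sigma,\varphi+\pi)=-\lambda(\sigma,\varphi)$. For such fields (3) is nonnegative, and it vanishes only for $\lambda=\xi_1\cos\varphi+\xi_2\sin\varphi$. This proves assertion 2 at $\xi=0$. It follows for small $\xi$ by continuity of the eigenvalues. ∎

We now define a background metric $g_0$ on $N=S^2\times Y$. In both cases $\gamma$ is an even function times the round metric, because $-1\in\Gamma$.

*Case A (Theorem 2).* Here $Y$ is a flat torus, $\gamma$ is round, $g_0=\gamma+dy^2$, $q=0$, and $e_0=8\pi$. Let $Z$ be the set of maps $(M,\xi)$ with $M$ a Möbius transformation and $\xi\in Y$ constant. Again $T_zZ$ is the kernel of the second variation. No symmetry is imposed.

*Case B (Theorem 1).* Here $Y$ is $[-1,1]$ with its ends identified. Let $H$ be smooth, even, convex, and zero on $[-1,1]$. Let $\psi$ be smooth, odd, and nondecreasing, with $\psi(s)=s$ on $[0,3]$ and $\psi$ constant on $[4,\infty)$. For small $\epsilon$ set
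$$g_0=dy^2+\gamma_y,\qquad\gamma_y=\bar\gamma_{\epsilon\psi(y/\epsilon)}+\epsilon^2H(\psi(y/\epsilon))\,\gamma .$$
Thus $g_0=\bar g$ for $|y|\le\epsilon$ and $g_0\ge\bar g$ for $|y|\le2\epsilon$. In every $C^k(S^2)$ we have
$$\gamma_y-\gamma=O(\epsilon^2),\qquad\partial_y\gamma_y=O(\epsilon),\qquad\partial_y^2\gamma_y=O(1).$$
Let $\pi(y)=\operatorname{sgn}(y)\min\{|y|,2\epsilon,(1-|y|)/2\}$. Since $\partial_y\bar\gamma_y=O(y)$, we can fix $H'(2)$ so large that $\gamma_y>\gamma_{\pi(y)}$ for $|y|>2\epsilon$, with a margin $c\epsilon^2$ for $|y|\ge3\epsilon$.

In the next two lemmas we consider metrics $g_j=(1+h_j)g_0$ with $h_j\to0$ in $C^2$, and boundary values converging smoothly to $\omega\mapsto(\omega,y_0)$. In Case B we also let $\epsilon=\epsilon_j\to0$ and take $y_0=0$. We assume there that $h_j=o(\epsilon_j^2)$, and that the boundary values and the support of $h_j$ lie in $\{|y|<\epsilon_j\}$.

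We use the following facts from [SU1, SU2, Lu]. A minimizer on $B^3$ with smooth boundary values has finitely many singular points, all interior, and it satisfies the monotonicity formula. A sequence of minimizers with bounded energy subconverges strongly on compact sets to a minimizer. The convergence is $C^{1,\alpha}$ near regular points of the limit, including boundary points if the energies converge. The proofs apply unchanged to target metrics converging in $C^1$, as ours do. Compare [HL] for the next lemma.

**Lemma 2.** *Let $f_j=(f_j^1,f_j^2)$ be minimizers. Then $f_j\to f_0=(x/|x|,y_0)$ in $C^1_{\rm loc}(\bar B^3\setminus\{0\})$. For large $j$, $f_j$ has exactly one singular point $a_j$. If $r_j\to0$, then the maps $f_j(a_j+r_jx)$ subconverge in $C^1_{\rm loc}(\mathbb R^3\setminus\{0\})$ to $(Rx/|x|,y)$ for some $R\in SO(3)$ and $y\in Y$. In Case B, $|f_j^2|\le2\epsilon_j$.*

*Proof.* We first apply the coarea argument of [ABL]. Let $v$ be a minimizer into $(S^2,\gamma)$ with the identity as boundary values. Let its singular points be $b_i$, with degrees $d_i$. For a regular value $\omega$, the curve $v^{-1}(\omega)$ has boundary $[\omega]-\sum d_i[b_i]$. Its length is therefore at least $1-\omega\cdot\sum d_ib_i$. Since $\gamma$ is even,
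$$E(v)\ge2\int\operatorname{length}(v^{-1}(\omega))\,dA_\gamma(\omega)\ge e_0 .$$
Equality forces almost every preimage to contain a segment parallel to $\omega$ that joins $\omega$ to some $b_i$. Hence $v=x/|x|$. It follows that $E(f_j)\to e_0$ and $f_j\to f_0$.

The map $f_j^1$ has nonzero degree about some singular point $a_j$, and $a_j\to0$. The density at $a_j$ is at least $e_0-o(1)$. By monotonicity, $r^{-1}\int_{B_r(a_j)}|Df_j|^2\to e_0$ uniformly in $r\le1-|a_j|$. So every limit of the rescaled maps is a homogeneous minimizer of density $e_0$, and is smooth away from $0$. Taking $r_j$ to be the distance to a second singular point shows that there is none.

The limit has degree one and energy $e_0$ on $S^2$. Thus it is $(M,y)$ with $M$ Möbius and $y$ constant. Every minimizer that is smooth near $\partial B^3$ satisfies
$$\int_{\partial B^3}|Df|^2\,x\cdot e-2\langle\partial_rf,\partial_ef\rangle=0\qquad(e\in\mathbb R^3). \tag{4}$$
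For the limit this is the balancing condition $\int M^{-1}\,dA_\gamma=0$ of [BCL]. Write $M^{-1}$ as a rotation composed with the time $s$ flow $M_s$ of $\nabla(e\cdot\omega)$, where $|e|=1$. The integral $\int e\cdot M_s\,dA_\gamma$ is strictly increasing in $s$ and vanishes at $s=0$. So $M$ is a rotation.

In particular $Df_j^1$ vanishes nowhere. In Case B, replacing $f_j^2$ by $\pi(f_j^2)$ strictly lowers the energy density wherever $|f_j^2|>2\epsilon_j$. This gives the last assertion. ∎

**Lemma 3.** *For large $j$ the minimizer is unique.*

*Proof.* Suppose that $f_j\ne f_j'$ are minimizers with the same boundary values, and with singular points $a_j$ and $a_j'$.

Consider a locally uniform limit $w=(w^1,w^2)$ of normalized differences of these maps, or of rescalings with a common limit. We subtract the two equations and use $W^{2,p}$ estimates. Such limits then exist whenever the normalized differences are locally bounded, and the convergence is $C^1$. In Case B the equation for $f^2$ is, up to terms involving $h_j$,
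$$\Delta f^2=\tfrac12\textstyle\sum_i(\partial_y\gamma_y)(\partial_if^1,\partial_if^1).$$
The coefficient obtained by differentiating this in $y$ has a weak limit, and $\partial_y^2\gamma_y\ge\partial_y^2\bar\gamma_y$ for $|y|\le2\epsilon$. All the other coefficients converge uniformly to those of the product metric. Hence $w^1$ is a Jacobi field along $Rx/|x|$, and $\Delta w^2=|x|^{-2}Pw^2$ with $P$ bounded and $P\ge q(Rx/|x|)$. In Case A the same holds with $P=0$.

Put $t=-\log|x|$ and $n(t)=e^{-t}\|w(t)\|^2_{L^2(S^2)}$. The tangential Jacobi operator on $S^2$ is nonnegative, so Lemma 1 gives $n''\ge cn$ with $c>0$. Consequently:

$(*)$ *A solution that is $O(|x|^{-1/2})$ vanishes if it is defined on $\mathbb R^3\setminus\{0\}$, or if it is defined on $B^3\setminus\{0\}$ and is zero on $\partial B^3$.*

Let $\Psi_j(x)=x+\chi(x)(a_j'-a_j)$, where $\chi\in C_c^\infty(B^3)$ equals $1$ near $0$. Set
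$$m_j=|a_j'-a_j|+\max_x|x-a_j|^{1/2}\operatorname{dist}\bigl(f_j(x),f_j'(\Psi_jx)\bigr).$$
Then $0<m_j\to0$. Along a subsequence, $(a_j'-a_j)/m_j\to e$ and $(f_j'-f_j)/m_j\to w$. Here $w=0$ on $\partial B^3$ and $w+\partial_ef_0=O(|x|^{-1/2})$.

Both $\partial_ef_0$ and $|x|\partial_ef_0$ are Jacobi fields, so $(*)$ gives $w=(|x|-1)\partial_ef_0$. Now subtract (4) for the two maps and divide by $m_j$. In the limit we obtain $\int_{\partial B^3}|\partial_ef_0|^2=0$. (Linearized stationarity is used similarly in [Li].) Thus $e=0$ and $w=0$.

The maximum in $m_j$ is therefore attained at a distance $r_j\to0$ from $a_j$. Rescale $f_j$ about $a_j$, and $f_j'$ about $a_j'$, by $r_j$. On compact sets the rescaled maps are at distance at most $d_j|x|^{-1/2}$, with equality somewhere on the unit sphere. Their limits are homogeneous, hence equal, so $d_j\to0$. Dividing the difference by $d_j$ produces a nonzero solution on $\mathbb R^3\setminus\{0\}$. This contradicts $(*)$. ∎

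In Case B we now fix a small $\epsilon$, and we introduce the potential. Let $\rho>0$ be small, and write $S=(\tan\lambda-\rho)^{-1}$. Choose a smooth function $k\ge0$ on $S^2$, invariant under the antipodal map and supported in $\{\rho\le|\tan\lambda|\le2\rho\}$, such that
$$k=e^{-S}\bigl(1+\cos(\varphi+S)\bigr)\qquad\text{for }\rho<\tan\lambda<\tfrac32\rho .$$
Let $V(\xi)=\int_{C_\xi}k\,d\ell$. Then $V=0$ for $|\xi|\le\rho$.

For $\xi=re^{i\theta}$ with $r>\rho$, put $s=(r-\rho)^{-1}$. On $C_\xi$ we have $\tan\lambda=r\cos(\varphi-\theta)$ and $d\ell=\sqrt{1+r^2}\cos^2\lambda\,d\varphi$. Substitute $\varphi=\theta+\varphi'/s$. As $s\to\infty$ we have $S-s\to\rho\varphi'^2/2$, while $S-s\ge c\varphi'^2$. Also $\partial_rS=-S^2\cos(\varphi-\theta)$. With $\kappa=2^{-1/4}$ and $\theta'=\theta+s+\pi/8$, dominated convergence gives
$$\begin{aligned}V&=C_0s^{-1}e^{-s}\bigl(1+\kappa\cos\theta'+o(1)\bigr),\\ \partial_\theta V&=C_0s^{-1}e^{-s}\bigl(-\kappa\sin\theta'+o(1)\bigr),\\ \partial_rV&=C_0s\,e^{-s}\bigl(1+\kappa\cos\theta'+\kappa\sin\theta'+o(1)\bigr).\end{aligned}\tag{5}$$

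In Case B let $h=\chi(\sigma)k(\omega)$, with $\chi\ge0$ even and compactly supported. In Case A let $h\ge0$ be a function on $Y$ equal to $V/e_0$ near the disk $|y|\le\rho$. Normalizing $\chi$, we have in both cases
$$\int h(z)|dz|^2=V(\xi(z))$$
for $z\in Z$ with $\xi(z)$ near that disk. Since $\kappa<1$, there is a slightly larger open disk $O$ such that, for $\xi(z)\in\bar O$,
$$|\nabla V|\ge cV,\qquad|\nabla V|+\sup_{z(S^2)}\bigl(|h|+|\nabla h|+|\nabla^2h|\bigr)\le CV^{3/4}, \tag{6}$$
and $V>0$ when $|\xi|>\rho$. In Case B we take $\rho$ so small that these spheres and the support of $h$ lie in $\{|y|<\epsilon/2\}$.

Choose $\xi_0\in O$ with $0<6V(\xi_0)<\min_{\partial O}V$. Choose $z_0\in Z$ over $\xi_0$, equal to $(\mathrm{id},\xi_0)$ in Case A and close to $(\mathrm{id},0)$ in Case B. The final metric is
$$g_\delta=(1+\delta h)g_0,$$
with $\delta$ small. By Lemma 3, the minimizer bounded by $z_0$ inherits the symmetries of $z_0$, so its singular point is $0$. Its energy is at most $e_0+\delta V(\xi_0)$, the energy of the cone over $z_0$.

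In Case B let $f$ be this minimizer. In Case A let $f$ be any minimizer with boundary values in a small neighborhood $U$ of $z_0$, chosen after $\delta$. By compactness, its singular point $a$ tends to $0$ as $U$ shrinks. Put
$$r(t)=(1-|a|)e^{-t},\qquad u(t)(\omega)=f(a+r(t)\omega),\qquad G(t)=\frac1{r(t)}\int_{B_{r(t)}(a)}|Df|^2-e_0 .$$
We may assume that $G(0)\le2\delta V(\xi_0)$. With $\tau$ the tension field on $S^2$, the equation and the monotonicity formula read
$$\nabla_tu_t-u_t+\tau(u)=0,\qquad G=E(u)-e_0-\|u_t\|_2^2,\qquad G'=-2\|u_t\|_2^2 .$$
Lemma 2 bounds all derivatives of $u$ for $t\ge\frac12$, and $u_t$ solves the linearized equation. Hence, for $t\ge1$,
$$\|u_t\|_{C^0}^2+\|\tau(u)\|_{C^0}^2\le CD(t),\qquad D(t):=G(t-1)-G(t+1). \tag{7}$$

For $t\ge1$ write $u(t)=\exp_{z(t)}\nu(t)$, with $z(t)\in Z$ and $\nu(t)\perp T_{z(t)}Z$. (In Case B this is done in the metric $\bar g$.) Put $\xi(t)=\xi(z(t))$. We claim that $G\ge0$, that $z(t)$ stays in a fixed compact set, and that as $\delta\to0$ we have $\xi(1)\to\xi_0$ and $\nu\to0$ in $C^2$, uniformly in $t$.

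In Case A this follows from Lemma 2 and the inequality $g_\delta\ge g_0$. In Case B, Lemma 2 puts every $u(t)$ in a small $C^1$-neighborhood of the equivariant rotations of $\Sigma_0$. There $g_\delta\ge\bar g$ along $u(t)$, so Lemma 1 gives
$$E(u(t))-e_0\ge c\|\nu(t)\|_{W^{1,2}}^2 .$$
Letting $t\to\infty$ shows that $G\ge0$. Then (7) gives $\|\nu\|^2_{W^{1,2}}\le C\delta$, and we interpolate. Finally, $\|u(1)-u(0)\|_2^2\le CG(0)$.

**Lemma 4.** *Let $\phi=\exp_z\nu$ be as above, with $\xi(z)\in\bar O$, and write $V=V(\xi(z))$. For small $\delta$,*
$$|E(\phi)-e_0-\delta V|\le C\|\tau(\phi)\|_2^2+C\delta^2V^{3/2}.$$
*If $\phi$ is harmonic, then $V=0$ and $\nu=0$.*

*Proof.* Let $\|\nu\|$ be the $W^{2,2}$ norm, which controls the supremum. The Jacobi operator of $g_0$ is invertible on the complement of $T_zZ$. The tension fields for $g_0$ and $g_\delta$ differ by $O(\delta|\nabla h|(\phi))$, which is $O(\delta V^{3/4}+\delta\|\nu\|)$ by (6). Hence
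$$\|\nu\|\le C\|\tau(\phi)\|_2+C\delta V^{3/4}.$$
Every $z$ is critical for $g_0$, with energy $e_0$. So Taylor's formula and (6) give
$$E(\exp_z\nu)=e_0+\delta V+O\bigl(\|\nu\|^2+\delta V^{3/4}\|\nu\|\bigr).$$
This proves the inequality. The same error bound holds for the derivative in $z$, with $\nu$ transported along $Z$. If $\phi$ is harmonic, it follows that $\delta|\nabla V|\le C\delta^2V^{3/2}$. By (6), $V=0$, and then $\nu=0$. ∎

Let $v(t)=\delta V(\xi(t))$. As long as $\xi(t)\in O$, Lemma 4, (6) and (7) give
$$|G-v|\le C(D+v^{3/2}),\qquad|v'|\le Cv^{3/4}D^{1/2}. \tag{8}$$

Fix $\eta\le\frac1{10}$. Suppose that at some time $t$ we have $\xi(t)\in O$ and
$$0<v(t)\le5\delta V(\xi_0),\qquad G(t-1)\le3v(t). \tag{9}$$
Then $D\le3v(t)$ from time $t$ onward, and $\int_t^\infty D\le6v(t)$. By (8), the relative change of $v$ on $[t,t+T]$ is $O(Tv(t)^{1/4})$. Moreover $D(t')\le6v(t)/(T-1)$ for some $t'\in[t,t+T-1]$. So if $T=T(\eta)$ is large, and $v(t)$ is small in terms of $\eta$, then
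$$|v-v(t)|\le\eta v(t)\ \text{ on }[t,t+T],\qquad|G(t')-v(t)|\le\eta v(t). \tag{10}$$
The first inequality also prevents $\xi$ from reaching $\partial O$.

For small $\delta$, (9) holds at $t=1$. Take $\eta=\frac1{10}$. Since $G$ is nonincreasing, (10) gives
$$G(t+T-1)\le\tfrac{11}9v(t+T),\qquad v(t+T)\le\tfrac{11}9G(0).$$
So (9) holds at $t+T$. By induction, $\xi(t)\in O$ and $v(t)>0$ for all $t\ge1$, and (9) holds for all large $t$.

The subsequential limits of $u(t)$ are harmonic. By Lemma 4 they lie in $Z$, and $v(t)\to0$. Thus $s(t)\to\infty$. We may now apply (10) for arbitrarily small $\eta$, both at $t$ and at $t-T$. The monotonicity of $G$ then gives
$$G(t)/v(t)\to1. \tag{11}$$

Suppose that $\theta(t)$ converged to some $\theta_*$. Because $\kappa\sqrt2>1$, the function $e^{-s}(1+\kappa\cos(\theta_*+s+\pi/8))$ is strictly increasing on some interval $[s_1,s_2]$. Let $t_n<t_n'$ be the first times at which $s(t)$ equals $s_1+2\pi n$ and $s_2+2\pi n$. By (5), $v(t_n')/v(t_n)$ tends to a limit greater than $1$. This contradicts (11), since $G$ is nonincreasing.

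So the limit set of $\xi(t)$ is a connected subset of the circle $|\xi|=\rho$ containing more than one point. Each of its points gives a tangent map, with image $\Sigma_\xi$ or $S^2\times\{\xi\}$. This proves Theorems 1 and 2. ∎

**Proof of Theorem 3.** We use new notation, and work with maps from $S^3\subset\mathbb C^2$ to $\hat{\mathbb C}=\mathbb C\cup\{\infty\}$. Let
$$U_w=\frac{z_1^6-z_2^6}{z_1^6+z_2^6+wz_1^2z_2^2},\qquad\phi=U_0,\qquad v=\partial_wU_w|_{w=0}.$$
Let $\Gamma\subset U(2)$ be generated by $\operatorname{diag}(-1,1)$, $\operatorname{diag}(e^{2\pi i/3},e^{-2\pi i/3})$, and the exchange of $z_1$ and $z_2$. On $\hat{\mathbb C}$, the diagonal elements act trivially and the exchange acts by $\zeta\mapsto-\zeta$. All maps and variations will be equivariant. All metrics will be conformal and invariant under $\zeta\mapsto-\zeta$.

Let $T$ be the unit Hopf field and $\eta$ its dual form. For a unit vector $X\perp T$ put $\bar\partial u=\frac12(du(X)+i\,du(iX))$. If $\Omega$ is the area form of the target, then
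$$|du|^2=|Tu|^2+4|\bar\partial u|^2+2\,u^*\Omega(X,iX).$$
For a family $u_s$, with $u'=\partial_su$, the derivative of $u^*\Omega$ is $d(\Omega(u',du))$. Since $d\eta(X,iX)=2$ and $d\eta(T,\cdot)=0$, Stokes' theorem gives
$$\frac d{ds}E(u_s)=\frac d{ds}\int\bigl(|Tu|^2+4|\bar\partial u|^2\bigr)+4\int\langle iu',Tu\rangle. \tag{12}$$
This identity is linear in the metric. It shows that, for every metric, the maps $e^x\phi$ $(x\in\mathbb C)$ are harmonic and have a common energy $e_*$.

Decompose a variation of $\phi$ into modes $\xi_k$ with $T\xi_k=-ik\xi_k$. Only even $k$ occur, because $-1\in\Gamma$. By (12), the quadratic term of the energy is
$$Q(\xi)=\sum_k\int4|\bar\partial\xi_k|^2+(k^2-2k)|\xi_k|^2\ \ge0. \tag{13}$$
Its kernel is spanned by the fields $A\,(z_1^6+z_2^6)^{-2}\partial_\zeta$, with $A$ a homogeneous polynomial of degree $12$ or $10$. Equivariance means that
$$A\in(z_1^6-z_2^6)\,\mathbb C[z_1^2z_2^2,\ z_1^6+z_2^6].$$
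So for every metric the kernel is spanned over $\mathbb C$ by $\phi\,\partial_\zeta$ and $v$.

Let $\mathcal H$ be the orthogonal complement of the kernel and let $\exp$ be the exponential map, both for the round metric $g_0$. Maps near $\phi$ can be written uniquely as
$$e^x\exp_\phi(wv+\nu),\qquad x,w\in\mathbb C,\quad\nu\in\mathcal H. \tag{14}$$
By the implicit function theorem, there is a unique small $\nu=\nu(x,w)=O(|w|^2)$ at which the energy is stationary in $\nu$. Call the resulting energy $F(x,w)$. The Hopf action rotates $w$. So, with $\sigma=|w|^2$,
$$F=e_*+c_2(x)\sigma^2+c_3(x)\sigma^3+O(\sigma^4).$$

We will prescribe $c_2$ exactly while making $c_3$ negative. This is possible because the branch value $e^x$ of $e^x\phi$ moves with $x$, and these coefficients depend on the metric at the branch value through fractional Laplacians of different orders.

Use $y=\log\zeta$ as a coordinate near $\zeta=1$. For a smooth real function $h$ supported in a small fixed disk about $y=0$, consider the metric $g_0+h|dy|^2$, modified symmetrically near $\zeta=-1$. Write $h_x=h(\cdot+x)$. Pulling back by $e^x$, we see that $c_2(x)$ and $c_3(x)$ are the coefficients at $0$ for the metric $(e^x)^*g_0+h_x|dy|^2$.

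**Lemma 5.** *There are constants $\kappa_2,\kappa_3>0$, and a smooth function $\mathcal S$ defined near $0$ in $\mathbb C\times C^{1/4}$ with bounded derivatives of each order, such that*
$$c_2(x)=-\kappa_2(-\Delta)^{1/6}h(x)+\mathcal S(x,h_x).$$
*If $h$ is small in $C^{1/4}$ and ranges over a bounded subset of $C^{3/2}$, then*
$$c_3(0)=-\kappa_3(-\Delta)^{5/6}h(0)+O(1).$$

*Proof.* We consider the metric $(e^x)^*g_0+h|dy|^2$. For real $w$, let $E_n$ be the coefficient of $w^n$ in the energy of
$$u=\exp_\phi(wv+w^2\nu_2+w^3\nu_3).$$
Then $c_2$ is the minimum of $E_4$ over $\nu_2\in\mathcal H$, where we may take $\nu_3=0$. With $\nu_2$ the minimizer, $c_3$ is the minimum of $E_6$ over $\nu_3\in\mathcal H$. By Hopf equivariance the minimizers contain only modes with $|k|\le6$. We restrict to these modes, so that $T$ is bounded in all our norms.

The contribution of $(e^x)^*g_0$ is smooth in $x$ and satisfies all the bounds below. By symmetry, it suffices to study the contribution of $h$ near the circle $z_2=0$. There we use the fiber angle $\alpha$ and a holomorphic function $z$ of $z_2/z_1$ with $y\circ\phi=z^6$. In the coordinate $y$,
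$$u=z^6+wu_1+w^2u_2+\cdots,\qquad u_1=v=e^{-2i\alpha}z^2B(z),$$
with $B$ smooth and $B(0)\ne0$.

By (12), the contribution of $h$ to $E_n$ is a sum of terms $\int(\nabla^jh)(z^6)\,\Pi$. Here $\Pi$ is a product of $j+2$ factors $u_l$, $Tu_l$, $\bar\partial u_l$ or their conjugates, with $l\ge1$ and the indices $l$ summing to $n$. The operator $\bar\partial$ occurs twice or not at all, and $\bar\partial v=0$. In listing terms we suppress $T$ and conjugation. We integrate by parts using $\partial_y=(6z^5)^{-1}\partial_z$ and its conjugate, after inserting a fixed cutoff. Each such integration lowers the order of vanishing of $\Pi$ at $z=0$ by six.

*The terms containing only $v$.* Since $Tv=-2iv$, these are the Taylor coefficients of
$$4w^2M(w)-8\int_0^wsM(s)\,ds,\qquad M(w)=\int h(z^6+wv)|v|^2 .$$
After integration in $\alpha$, the coefficients of $w^4$ and $w^6$ are positive multiples of $\int\Delta h\,|v|^4$ and $\int\Delta^2h\,|v|^6$. Changing variables to $y$, they become
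$$\int\Delta h\,|y|^{-1/3}B_2\,d^2y\qquad\text{and}\qquad\int\Delta^2h\,|y|^{1/3}B_3\,d^2y .$$
Each $B_i$ is a smooth function of $z$, is positive at $0$, and is invariant under the sixth roots of unity. Hence $|\nabla_y^l(B_i-B_i(0))|\le C|y|^{1/3-l}$.

The constants $B_i(0)$ give negative multiples of $(-\Delta)^{1/6}h(0)$ and $(-\Delta)^{5/6}h(0)$. To see this, recall that $|y|^{s-2}$ is a positive multiple of the kernel of $(-\Delta)^{-s/2}$ for $0<s<2$, and that $\Delta|y|^{1/3}=\frac19|y|^{-5/3}$. The remainders are bounded by
$$C\int_{|y|<1}|h-h(0)|\,|y|^{-2}\le C\|h\|_{C^{1/4}}$$
and
$$C\int_{|y|<1}|h-h(0)-y\cdot\nabla h(0)|\,|y|^{-10/3}\le C\|h\|_{C^{3/2}} .$$

*The other terms of $E_4$.* Those with $j=0$ require only $h\in C^0$. For $j=1$ we have $\Pi=v^2u_2$. One integration by parts bounds this term by
$$C\int|h(z^6)-h(0)|\bigl(|z|^{-2}|u_2|+|z|^{-1}|\nabla u_2|\bigr)\le C\|h\|_{C^{1/4}}\|u_2\|_{W^{1,2}} .$$
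So, apart from the fractional Laplacian, $E_4=Q(\nu_2)+\ell(\nu_2)+\ell_0$. Here $Q$ and $\ell$ are bounded on $W^{1,2}$, and $Q,\ell,\ell_0$ are smooth in $x$ and are bounded affine functions of $h\in C^{1/4}$. By (13), $Q$ is uniformly coercive on $\mathcal H$. The minimum $\ell_0-\frac14\langle Q^{-1}\ell,\ell\rangle$ is the required function $\mathcal S$.

*The other terms of $E_6$.* Suppose that $h$ is bounded in $C^{3/2}$. The elliptic equation for $\nu_2$ then has coefficients and right side bounded in $C^{1/2}$. So $\nu_2$ is bounded in $C^2$. We also have $|\nabla h(z^6)-\nabla h(0)|\le C|z|^3$.

For $j=3$ we have $\Pi=v^4u_2$, and two integrations by parts leave an integrand that is $O(|z|^{3+8-12})$. For $j=2$, $\Pi$ is $v^2u_2^2$, $v^2(\bar\partial u_2)^2$, or $v^3u_3$. One integration by parts bounds the first two by a constant and the third by $C\|u_3\|_{W^{1,2}}$. Terms with $j\le1$ need no integration by parts.

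Thus, apart from the fractional Laplacian, $E_6=Q(\nu_3)+O(1+\|\nu_3\|_{W^{1,2}})$. The minimum of this expression is $O(1)$. ∎

**Lemma 6.** *There is a smooth metric $g$ with $c_2\equiv0$ near $0$ and $c_3(0)<0$. Moreover, for every smooth real function $a$ supported sufficiently near $0$, there are smooth metrics $g_\delta$, converging smoothly to $g$ as $\delta\to0$, for which $c_2=\delta a$ on a fixed neighborhood of $0$.*

*Proof.* We seek $h$ in the form
$$h=-\kappa_2^{-1}\chi_0\,(-\Delta)^{-1/6}\theta,$$
where $\chi_0$ is a fixed cutoff equal to $1$ near $0$, and $\theta$ is supported near $0$. The map $\theta\mapsto h$ is bounded from $L^{24}$ to $C^{1/4}$. By Lemma 5, for small $x$,
$$c_2(x)=\theta(x)+\mathcal R(x,\theta_x).$$
Here $\mathcal R$ is smooth near $0$ in $\mathbb C\times L^{24}(\mathbb C)$, with bounded derivatives of each order. It includes the error caused by $\chi_0$, which is a bounded linear functional of $\theta_x$ depending smoothly on $x$.

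Let $\chi$ be a cutoff equal to $1$ for $|x|\le\rho$ and supported in $|x|\le2\rho$. For $|b|\le3\rho$ and small $A\in L^{24}$, consider the equation
$$\theta(x)=A(x)-\chi(x+b)\,\mathcal R(x+b,\theta_x).$$
Fix $\rho$ small. Then $\|\chi\|_{24}$ is small, and the right side is a contraction on a small ball in $L^{24}$. It is smooth in $(b,A,\theta)$, because $\theta\mapsto(x\mapsto\theta_x)$ is a bounded linear map into the continuous $L^{24}$-valued functions. So the solution $\Theta(b,A)$ is smooth, with bounded derivatives of each order.

Let $A$ be smooth and supported in $|x|<\rho$, and put $\theta=\Theta(0,A)$. By uniqueness,
$$\theta_b=\Theta(b,A_b). \tag{15}$$
Thus $b\mapsto\theta_b$ is smooth into $L^{24}$. It follows that $\theta$ is smooth, and that it depends continuously on $A$ in $C^\infty$. The resulting metric has $c_2=A$ for $|x|\le\rho$.

Now take $A=r^{13/10}A^1(x/r)$, where $A^1\ge0$ is a nonzero bump function supported in $1<|x|<2$, and let $r\to0$. Then $A$ is bounded in $C^{13/10}$. Also $\|\nabla^lA\|_{24}\le Cr^{\beta-l}$, where
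$$\beta=\tfrac{13}{10}+\tfrac1{12}>\tfrac43 .$$
So $b\mapsto A_b$ is bounded in $C^\beta(\mathbb C;L^{24})$. By (15), $\theta-A=-\chi(x)\mathcal R(x,\theta_x)$ is bounded in $C^\beta$. In particular $(-\Delta)^{2/3}(\theta-A)(0)$ is bounded.

Since $\frac{13}{10}+\frac13>\frac32$, the function $h$ is bounded in $C^{3/2}$. Lemma 5 therefore gives
$$c_3(0)=\frac{\kappa_3}{\kappa_2}(-\Delta)^{2/3}A(0)+O(1)=-c\,r^{-1/30}+O(1)$$
with $c>0$. Fix $r$ so small that this is negative, and let $g$ be the resulting metric. It has $c_2=0$ for $|x|\le r$. To obtain $g_\delta$, replace $A$ by $A+\delta a$. ∎

In the variable $t=-\log|(z_1,z_2)|$, the harmonic map equation on $B^4\setminus\{0\}$ is
$$\nabla_tu_t-2u_t+\tau(u)=0. \tag{16}$$

**Lemma 7.** *There are a neighborhood $\mathcal U$ of $0$ in $\mathbb C^2$ and a constant $c>0$ with the following property. For every metric sufficiently $C^\infty$-close to $g$, there is a continuous local flow on $\mathcal U$ whose trajectories $p=(x,w)$ satisfy*
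$$\frac d{dt}F(p)\le-c\bigl(|\dot p|^2+|\nabla F(p)|^2\bigr). \tag{17}$$
*Each trajectory gives a smooth solution of (16) of the form (14), with uniformly bounded first derivatives and with $\|\nu-\nu(x,w)\|_{W^{1,2}}\le C|\nabla F|$.*

*Proof.* We use center manifold reduction (see [M]). With $u=\exp_\phi\xi$, equation (16) becomes
$$\xi_{tt}-2\xi_t-L\xi=\mathcal N(\xi,\xi_t).$$
Here $L\ge0$ is the Jacobi operator, and $\mathcal N:W^{3,2}\times W^{2,2}\to W^{2,2}$ is smooth and vanishes to second order. On the $\mu$-eigenspace of $L$, the linear equation has exponents $1\pm\sqrt{1+\mu}$. So the center space of the first order system is $\ker L\times\{0\}$. On the complementary spectral subspace, eigenfunction expansion gives a Green's function of norm at most $Ce^{-2\beta|t|}$, for some $\beta>0$.

Cut off $\mathcal N$ so that its Lipschitz constant is small. The contraction principle then gives, for each $p'\in\ker L$, a unique solution on $\mathbb R$ that is $O(e^{\beta|t|})$ and has center component $p'$ at $t=0$. These solutions fill out an invariant graph
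$$(\xi,\xi_t)=(p',0)+\Psi(p'),$$
on which $p'$ obeys a Lipschitz differential equation. Near $0$ the cutoff is inactive, and the solutions are smooth by elliptic regularity. Shrinking the cutoff radius makes the Lipschitz constant of $\Psi$ as small as we wish. All constants are uniform for metrics near $g$.

Below, $o(1)$ denotes a quantity that is small with that radius. Along a trajectory, $\xi_t-\dot p'$ and $\xi_{tt}$ are $o(1)|\dot p'|$ in $W^{2,2}$. Hence (16) gives
$$\tau(u)=2\dot p'+o(1)|\dot p'| .$$
The chart (14) agrees with $\exp_\phi$ to first order. So $p=(x,w)$ is also a coordinate on the graph, and $\dot p=\dot p'+o(1)|\dot p'|$. Coercivity on $\mathcal H$ gives $\|\nu-\nu(x,w)\|_{W^{1,2}}\le C|\dot p|$.

The mixed second derivative of the energy in $p$ and $\nu$ vanishes at the origin. Replacing $\nu$ by $\nu(x,w)$ therefore changes the derivative of the energy in $p$ by $o(1)|\dot p|$. Since $dE=-2\langle\tau,\cdot\rangle$, we obtain
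$$\nabla F=-4\dot p+o(1)|\dot p|$$
in the $L^2$ inner product on $\ker L$. The lemma follows. ∎

Now let $r_0$ be small, and write $x=(r_0+s)e^{i\vartheta}$. We choose $a$ to be White's spiral:
$$a=0\ \text{ for }|x|\le r_0,\qquad a=e^{-1/s}\sin(\vartheta+1/s)\ \text{ for }0<s\le r_0,$$
cut off farther out. For $0<s\le r_0$, differentiation gives
$$|\nabla a|\ge c\,e^{-1/s}/r_0\ge c|a|/r_0,$$
with $c$ absolute. For the metric $g_\delta$ we have, on $\{|x|\le2r_0,\ \sigma\le\sigma_0\}\subset\mathcal U$,
$$F-e_*=\sigma^2\bigl(\delta a(x)-\sigma b(x,\sigma)\bigr).$$
Here $b\ge c>0$ and $\|b\|_{C^1}\le C$. These constants and $\sigma_0$ are independent of $r_0$, provided that $\delta$ is small in terms of $r_0$.

Let $P$ be the part of this region where $F>e_*$. On $P$ we have $0<\sigma\le C\delta a$, so $P$ stays away from $\sigma=\sigma_0$. For small $r_0$ it also follows that
$$|\nabla_xF|\ge\tfrac12\delta\sigma^2|\nabla a|\ge F-e_*\qquad\text{on }P. \tag{18}$$

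Fix $r_0$ and $\delta$, and let $\epsilon>0$. On $P\cap\{s\ge\epsilon\}$, (18) gives $\sigma^2\le C_\epsilon|\nabla F|$. Differentiating in $w$ gives
$$\sigma^{3/2}\delta a\le C\bigl(|\nabla_wF|+\sigma^{5/2}\bigr)\le C_\epsilon|\nabla F| .$$
Thus $F-e_*\le C_\epsilon|\nabla F|^{5/4}$ there. By (17), $-\frac d{dt}(F-e_*)^{1/5}\ge c_\epsilon|\dot p|$. We conclude:

$(**)$ *If a trajectory in $P$ goes from a point with $s\ge2\epsilon$ to a point with $s\le\epsilon$, then $F-e_*\ge c_\epsilon'>0$ at the first point.*

Choose $p_n\in P$ with $s(p_n)\to0$, and flow backward from $p_n$. By (17) and (18), the trajectory stays in $P$ until, after a finite time $T_n$, it reaches a point $q_n$ with $s=r_0$. By $(**)$, a subsequence of the $q_n$ converges to a point $q$ with $F(q)>e_*$. The limit points of the $p_n$ have $w=0$, so they are equilibria. The trajectory from $q$ cannot reach an equilibrium in finite time. Hence $T_n\to\infty$.

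The trajectory $p(t)$ from $q$ therefore exists in $\bar P$ for all $t\ge0$. Since $F$ strictly decreases along it, it lies in $P$. By (17) and (18), $F(p(t))\to e_*$. Passing to the limit in $(**)$ now shows that $s(t)\to0$, and hence $w(t)\to0$.

On $P$ we have $\sin(\vartheta+1/s)>0$. So $\vartheta(t)+1/s(t)$ stays in one interval of length $\pi$, and $\vartheta(t)\to-\infty$. The limit set of $p(t)$ is thus the whole circle $\{|x|=r_0,\ w=0\}$.

The corresponding solution of (16) defines a map $f$ on $B^4\setminus\{0\}$ with $|Df|\le C/|(z_1,z_2)|$. It has finite energy, and its tangent maps at $0$ are exactly the maps $e^x\phi$ with $|x|=r_0$. ∎

## Remarks

The map in Theorem 3 is weakly harmonic and stationary across the origin. Indeed, cutting off a test field in $B_r$ produces errors of size $O(r)$. Its target metric can be taken as close to the round metric in $C^0$ as we wish.

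Multiplying the target by a torus and adding dummy variables to the domain preserves minimality and stationarity. So minimizers with nonunique tangent maps exist for every $m\ge3$ and every target dimension $n\ge3$. Stationary examples exist for all $m\ge3$ and $n\ge2$ with $(m,n)\ne(3,2)$. When dummy variables are added, the singularities are no longer isolated.

## Open questions

**1.** Can an energy *minimizing* map from $B^m$ to a surface have nonunique tangent maps when $m\ge4$? For minimizers, these are the only dimensions that remain undecided.

**2.** Can Theorem 1 hold for an open set of boundary values? The sphere $\Sigma_0$ is unstable, and our proof uses symmetry to avoid the unstable direction.

**3.** Are tangent maps unique for generic target metrics? This question from [W] is untouched by the examples here.
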